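\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\les}{\lesssim}
\newcommand{\lam}{\lambda}
\newcommand{\Lam}{\Lambda}
\newcommand{\Gam}{\Gamma}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\al}{\alpha}
\newcommand{\om}{\omega}
\newcommand{\p}{\partial}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\bv}{\mathbf v}
\newcommand{\sS}{\mathsf S}
\newcommand{\sN}{\mathsf N}
\newcommand{\ul}{\underline}

\begin{document}

\title[Blow-up for Dirac equations]{Finite time blow-up of 2d Hartree type Dirac equations}
\author{Claude}
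\date{Autonomous unpublished manuscript}

\begin{abstract}
We study large solutions of the 2d Dirac equation with nonlinearity $c(|\cdot|^{-\gamma}*\langle\psi,\beta\psi\rangle)\beta\psi$. For every mass-supercritical exponent $1<\gamma<2$, every real $c\neq0$ and every mass, we construct smooth compactly supported data whose solution blows up in finite time. The data can be taken small in any Sobolev space below the scaling index. For $0<\gamma<1$ we show that all solutions are global, so the threshold $\gamma=1$ is sharp. The singularity is produced by an infinite sequence of thin wave packets, each of which amplifies a tiny seed into a smaller copy of itself.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about large solutions of the Cauchy problem
\begin{equation}\label{maineq}
\left\{\begin{array}{l}
(-i\p_t+\al\cdot D+m\beta)\psi=(V*\langle\psi,\beta\psi\rangle)\beta\psi\quad\text{in }\R^{1+2},\\
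\psi(0)=\psi_0.
\end{array}\right.
\end{equation}
The spinor $\psi$ takes values in $\mathbb C^2$, $D=-i\nabla$, $m\ge0$, and
\[
\al^1=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad
\al^2=\begin{pmatrix}0&-i\\i&0\end{pmatrix},\qquad
\beta=\begin{pmatrix}1&0\\0&-1\end{pmatrix}.
\]
The potential is $V=c|x|^{-\gamma}$ with $0<\gamma<2$ and $c\in\R\setminus\{0\}$.

The charge $\|\psi(t)\|_{L^2}^2$ is conserved. The scaling of the massless equation preserves $\dot H^{(\gamma-1)/2}$, so the problem is mass-subcritical for $\gamma<1$ and mass-supercritical for $\gamma>1$. The nonlinearity is locally Lipschitz on $H^s$, $s\ge2$, with the usual tame bounds. Hence each $\psi_0\in C_c^\infty$ has a unique maximal smooth solution on an interval $[0,T^*)$. Its support spreads with speed at most one, because $\psi$ solves a linear Dirac equation with a bounded potential. We ask whether $T^*$ can be finite.

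We work with a real form of \eqref{maineq}. A constant unitary change of the unknown replaces $(\al^1,\al^2,\beta)$ by $(\beta,\al^1,\al^2)$. Put
\[
Q=(\beta,\al^1),\qquad J=\begin{pmatrix}0&-1\\1&0\end{pmatrix},\qquad \cD=\p_t+Q\cdot\nabla,\qquad \nu=2-\gamma.
\]
The new spinor solves $\cD\psi=MJ\psi$ with $M=m-2V*\det(\operatorname{Re}\psi,\operatorname{Im}\psi)$, and $-2V*{}=c'|D|^{-\nu}$ for some real $c'\ne0$. For the real $2\times2$ matrix $U=(\operatorname{Re}\psi,\,c'\operatorname{Im}\psi)$ the equation becomes
\begin{equation}\label{realeq}
\cE(U):=\cD U-M[U]JU=0,\qquad M[U]:=m+|D|^{-\nu}\det U.
\end{equation}
Note that $\cE(UG)=\cE(U)G$ for $G\in SL(2,\R)$. This symmetry goes back to Galindo \cite{gal}. If the columns of $U$ are constant multiples of each other, the equation is linear. This is the Majorana condition of \cite{chagla,ozya}.

The small data problem for \eqref{maineq} was studied by Cho, Lee and Ozawa \cite{clo} in $H^s$ for $s>\gamma-1$ and $1<\gamma<2$. They also obtained obstructions to linear scattering for $\gamma\le1$. Lee and Yang \cite{leya} proved small data modified scattering for the related nonlinearity $(|x|^{-1}*|\psi|^2)\psi$. For the Yukawa potential, which is subcritical in 2d, Tesfahun \cite{tes} proved small data scattering, and Georgiev and Shakarov \cite{geosha} proved global existence for large data. For critical and supercritical Dirac equations the large data results are conditional \cite{chl}, or concern data near the Majorana condition \cite{cahe} or near the nonrelativistic limit \cite{chn}.

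Much less is known about singularities. Blow-up occurs for Dirac equations without gauge invariance \cite{danok}. It also occurs for the semi-relativistic Hartree equation \cite{frle}, by a virial argument which uses the positivity of the kinetic energy. That positivity is absent in \eqref{maineq}. For one-dimensional Dirac models see the nonexistence result \cite{hupe} on self-similar blow-up. We know of no earlier blow-up result for \eqref{maineq}. Our main theorem gives one in the whole supercritical range.

\begin{thm}\label{mainthm}
Let $1<\gamma<2$, $c\ne0$ and $m\ge0$. Let $0\le s<\frac{\gamma-1}2$ and $\delta>0$. Then there is $\psi_0\in C_c^\infty(\R^2;\mathbb C^2)$, supported in $\{|x|<\delta\}$ and with $\|\psi_0\|_{H^s}<\delta$, whose solution has maximal existence time $T^*<\delta$. For some $b>0$ and all $t$ close to $T^*$,
\[
\|\psi(t)\|_{\dot H^{\frac{\gamma-1}2}}\gtrsim\|\psi(t)\|_{L^{\frac4{3-\gamma}}}\ge(T^*-t)^{-b}.
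\]
Moreover, $\psi(t)$ converges in $C^\infty(\R^2\setminus\{0\})$ as $t\uparrow T^*$.
\end{thm}

Let us describe the mechanism. To leading order a high-frequency packet is a column, fixed by its direction of travel, times an amplitude which is a row vector. It has rank one, so it generates no potential. When a weak packet of frequency $\lam'$ crosses a strong packet with real amplitude $P$, its amplitude obeys
\[
\dot a=\mathrm{const}\cdot\lam'^{-\nu}(P\wedge a)P.
\]
We take the strong packet to be a thin needle along which the direction of $P$ turns, and we send the weak packet down its length. The equation then reduces to $f''=Wf$ with a large $W\ge0$, and the weak packet grows exponentially.

The weak packet is itself a much thinner needle, lying across the first one. Its points are amplified slightly differently, so its amplitude also turns along its length when it comes out. After an $SL(2,\R)$ transformation it is a smaller copy of the first needle, and the process repeats. If lengths shrink by a factor $K$, the copy needs only about $K^{\nu-1}$ times the charge of its parent. This fraction is small exactly when $\gamma>1$. The amplification is so strong that all the seeds fit into one smooth initial datum.

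There are two difficulties. The potential acts instantaneously, so all old packets stay coupled to the new ones. Also, because $|\xi|^{-\nu}$ is large at low frequency, our bound for the linearized flow around a packet with $\Lam$ oscillations is only about $\exp(\Lam^\nu)$. We therefore solve the coupled system of all packets in Gevrey spaces, with an error $\exp(-\Lam^\theta)$ for some $\nu<\theta<1$. This uses $\gamma>1$ a second time.

\begin{rem}
Several ideas come from elsewhere. Blow-up through infinitely many layers, each amplified by the previous ones, was developed for fluids by C\'ordoba, Mart\'inez-Zoroa and Zheng \cite{cmz,cm}. It underlies the recent smooth singularities for the Euler equations \cite{oai,zheng,abc}. Chains of resonant transfers appear in \cite{ckstt}. Our profile expansions are those of weakly nonlinear geometric optics \cite{jmr}, with norms on formal series in the spirit of \cite{bk}. Solving backward from the singular time follows Merle \cite{merle}. The proof of Theorem \ref{mainthm} does not rely on a theorem from these papers.
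\end{rem}

The range of $\gamma$ cannot be extended below $1$.

\begin{thm}\label{global}
Let $0<\gamma<1$, $c\ne0$, $m\ge0$, and let $s\ge0$ be an integer. Then \eqref{maineq} is globally well-posed in $H^s(\R^2)$ for data of any size. In particular, $T^*=\infty$ for all $\psi_0\in C_c^\infty$.
\end{thm}

Theorem \ref{global} is a short consequence of null-form estimates of the kind used in \cite{dfs,tes}. It is proved in Section \ref{sec-global}. We do not settle the large data problem at $\gamma=1$, and we make no claim about the stability of our singular solutions.

\section{Notation and function spaces}

\subsection{Notations}
Until Section \ref{sec-global} we assume $1<\gamma<2$, that is, $0<\nu<1$.

\smallskip
\noindent(1) (Constants) We fix a small $\eta>0$ and then a large integer $n_0$. The indices $n,k$ are at least $n_0$. Constants do not depend on $n,k,n_0$ unless indicated. An exponent $C$ in $K^C$ or $\Gam^C$ is also independent of $\eta$. From now on $\al$ denotes a multi-index. For two rows or two columns, $a\wedge b=a_1b_2-a_2b_1$.

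\smallskip
\noindent(2) (Scales) Let $\mu=(1-\nu)/3$ and $\sigma=1+\eta$. Set
\begin{gather*}
\lam_n=\exp\big((1+\eta^2)^n\big),\qquad \Lam_n=\lam_n^\eta,\qquad K_n=\Lam_n^\eta=\lam_{n+1}/\lam_n,\\
N_n=\lceil\Lam_n^{\nu+\mu}\rceil,\qquad h_n=\Lam_n^{-\nu-2\mu},\qquad
\Gam_n=2^n,\qquad \ve_n=e^{-n^2},\qquad B_n=e^{n^4},\\
w_n=\Lam_n/\lam_n,\qquad \ell_n=\ve_{n-1}w_{n-1},\qquad t_n=-5\ell_n.
\end{gather*}
The $n$th packet has frequency $\lam_n$, thickness $w_n$ and length $\ell_n$. An omitted index is $n$.

Consecutive terms of the list $\Lam^\nu,N,h^{-1},\Lam$ have ratio $\sim\Lam^\mu$. In the list $\Gam,\ve^{-1},B,K$ each term is smaller than any fixed positive power of the next one, once $n_0$ is large. The lengths $\ell_n\gg w_n\gg\ell_{n+1}\gg w_{n+1}\gg w_{n+2}$ agree up to factors $K^C$. We take $\eta$ so small that
\[
\nu(1+\eta^2)-1+\eta\le-\mu,\qquad K^C\le\Lam^{\min(\mu,\nu)/2}
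\]
for the finitely many exponents $C$ which occur below.

\smallskip
\noindent(3) (Directions and amplitudes) For $\om=(\cos\vartheta,\sin\vartheta)$, the column $e(\om)=(\cos\frac\vartheta2,\sin\frac\vartheta2)^T$ satisfies
\[
(Q\cdot\om)e=e,\quad (Q\cdot\om)Je=-Je,\quad (Q\cdot J\om)e=Je,\quad (Q\cdot J\om)Je=e.
\]
Let $\om_n$ have angle $\frac{2\pi n}3+\frac1n$, and put
\begin{gather*}
e_n=e(\om_n),\qquad \kappa_n=e_n\wedge e_{n+1},\qquad d_n=\om_{n+1}-\om_n,\\
\vp_n=\lam_n(\om_n\cdot x-t),\qquad L_n=\p_t+\om_n\cdot\nabla.
\end{gather*}
Then $|\kappa_n|\sim|\om_n\wedge\om_{n+1}|\sim|d_n\wedge d_{n+1}|\sim1$. Define $A_n>0$ by
\begin{equation}\label{amp}
2\kappa_n^2\lam_{n+1}^{-\nu}A_n^2\ell_n=\Gam_n^2.
\end{equation}
It follows that
\begin{equation}\label{amp2}
A_n^2\ell_n^{1+\nu}\le K^C\Lam^\nu,\qquad \lam_{n+1}^{-\nu}A_{n+1}^2w_{n+1}\les\Gam^2\ve^{-1}K^{-\mu}.
\end{equation}

\smallskip
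\noindent(4) (Tubes and sectors) Define functions $X_n,Y_n$ by
\[
x-\om_nt=\ell_nX_nd_n+w_nY_nd_{n+1}.
\]
They are annihilated by $L_n$. Let
\begin{align*}
\cT_n&=\{t\le0,\ -2\le X_n\le-1,\ |Y_n|\le1\},\\
\Omega_n&=\{t\le-4\ell_{n-1},\ |x-\om_nt|\le n^{-3}|t|\}.
\end{align*}
The $n$th packet lives in $\cT_n$, and its seed arrives through $\Omega_n$. The singularity will be at $(t,x)=(0,0)$.

\smallskip
\noindent(5) (Cut-off functions) All cut-off functions are real and of a Gevrey order strictly between $1$ and $\sigma$. Fix $g_1\not\equiv0$ supported in $[-2,-1]$, and $g_2$ supported in $[-1,1]$ with $g_2(0)=g_2'(0)=1$. Put $g(X,Y)=g_1(X)g_2(Y)$. The model amplitude is the row
\[
\Phi_n=g(X_n,Y_n)\,(X_n,1).
\]
Fix a nondecreasing $\zeta_*$ going from $0$ to $1$, with $\zeta_*'$ supported in $(-\frac92,-4)$. Let $\zeta_n(t)=\zeta_*(t/\ell_n)$.

\smallskip
\noindent(6) A function $E$ is called \emph{$n$-negligible} if it is supported in $|x|\le1$ and $|\p_x^\al E|\le\lam_n^{C_\al}2^{-N_n}$ for all $\al$.

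\begin{lem}\label{geom}
Let $k'>k$ and $t\le0$. At time $t$ the distance from $\cT_k$ to $\cT_{k'}\cup\Omega_{k'}$ is $\gtrsim k^{-2}\ell_k$, unless $k'=k+1$ and $-3\ell_k\le t\le-\ell_k/2$. The sectors $\Omega_k$ are pairwise disjoint. An integral line of $L_k$ spends a time $\les w_{k+1}$ in $\cT_{k+1}$.
\end{lem}

\begin{proof}
We have $|\om_{k'}-\om_k|\gtrsim k^{-2}$, so the sectors are disjoint. On $\cT_k$,
\[
x-\om_{k'}t=t(\om_k-\om_{k'})+\ell_kX_kd_k+O(w_k).
\]
Let $k'\ge k+2$. Two sides of the triangle $\om_k,\om_{k+1},\om_{k'}$ have length $\sim1$, and the triangle is inscribed in the unit circle. So its area is $\gtrsim k^{-2}$, and $|x-\om_{k'}t|\gtrsim k^{-2}(|t|+\ell_k)$. For $k'=k+1$ the right-hand side is $(\ell_kX_k-t)d_k+O(w_k)$, which gives the same bound outside the stated interval. On the other hand, $|x-\om_{k'}t|\les k^{-3}|t|+\ell_{k'}$ on $\cT_{k'}\cup\Omega_{k'}$. The last claim follows from $|L_kY_{k+1}|\sim w_{k+1}^{-1}$.
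\end{proof}

\subsection{Gevrey spaces and truncated series}
Fix $n$ and let $T=5\ell_n$. We consider functions on $[t_n,0]\times\R^2$. For $\rho=(\rho_0,r)$ and $\al\in\mathbb N_0^3$ write $\rho^\al=\rho_0^{\al_0}r^{\al_1+\al_2}$, where $\p_0=\p_t$. Define
\[
|u|_\rho=\sum_\al\frac{\rho^\al}{\al!^\sigma}\sup|\p^\al u|,\qquad
[u]_\al=\frac{\rho^\al}{\al!^\sigma}\sup e^{-|\al|\frac{t-t_n}T}|\p^\al u|,\qquad
\|u\|_\rho=\sum_\al[u]_\al.
\]
Both norms are submultiplicative by Leibniz' rule, and $|u|_{\rho/3}\le\|u\|_\rho\le|u|_\rho$. A norm \emph{on a set} is obtained by restricting the suprema to that set.

To keep track of lost derivatives we use a formal variable $z$. Let $r\ge w_{n+1}$, $\rho=(w_{n+2},r)$ and $\rho^{(q)}=2^{-q/(N+1)}\rho$. Let $\cA_r$ be the space of polynomials $u=\sum_{q=0}^Nz^qu_q(t,x)$, multiplied modulo $z^{N+1}$, with norm
\[
\|u\|=\sum_{q=0}^N2^q\|u_q\|_{\rho^{(q)}}.
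\]
It is a Banach algebra. Functions are regarded as polynomials of degree zero. We write $\ul u=\sum_qu_q$ for the value at $z=1$. Then
\begin{equation}\label{ev}
|\ul u|_{\rho/6}\le\|\ul u\|_{\rho/2}\le\|u\|.
\end{equation}

We also use weighted norms, in which $|\p^\al u|$ is divided by a positive nondecreasing function of $t$. Lemmas \ref{alg}, \ref{transport} and \ref{high} hold for these norms with the same proofs.

\begin{lem}\label{alg}
On $\cA_r$ we have $\|z\nabla u\|\les N^\sigma r^{-1}\|u\|$ and $\|z\p_tu\|\les N^\sigma w_{n+2}^{-1}\|u\|$. Moreover,
\[
\|\ul{uv}-\ul u\,\ul v\|_{\rho/2}\le2^{-N}\|u\|\|v\|,\qquad
\|\ul{z\p_iu}-\p_i\ul u\|_{\rho/2}\le\lam^C2^{-N}\|u\|.
\]
\end{lem}

\begin{proof}
Let $\al+1_i$ be $\al$ with its $i$th entry raised by one, and let $\rho_i$ be the radius for the $i$th variable. Using $\rho^{(q+1)}$ on the left and $\rho^{(q)}$ on the right, we have
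\begin{equation}\label{der}
[\p_iu_q]_\al\les\rho_i^{-1}(|\al|+1)^\sigma2^{-|\al|/(N+1)}[u_q]_{\al+1_i}.
\end{equation}
This gives the first two bounds. The defect of the product consists of the terms $u_qv_{q'}$ with $q+q'>N$. The defect of the derivative is $-\p_iu_N$.
\end{proof}

\section{Null structure and linear estimates}

Every $2\times2$ matrix can be written as $e_ka+Je_kb$ with rows $a,b$. In these components $J$ acts by $(a,b)\mapsto(-b,a)$, and $e^{-ij\vp_k}\cD e^{ij\vp_k}$ acts by
\begin{equation}\label{comp}
(a,b)\mapsto\big(L_ka+\p_\perp b,\ (L_k-2ij\lam_k)b-2\p_\parallel b+\p_\perp a\big).
\end{equation}
Here $\p_\parallel=\om_k\cdot\nabla$ and $\p_\perp=J\om_k\cdot\nabla$. The component $b$ will be much smaller than $a$. The null structure consists of the identities
\begin{equation}\label{null}
\det(e_ka+Je_kb)=a\wedge b,\qquad \det(e_na+e_{n+1}a')=\kappa_n\,a\wedge a'.
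\end{equation}

\subsection{Transport estimates}
For $F$ vanishing near $t=t_n$ and $\tau\in\R$, let $(L_k-i\tau)^{-1}F$ be the solution which vanishes near $t=t_n$. This operator preserves support in $\cT_k$.

\begin{lem}\label{transport}
On $\cA_r$ we have
\begin{align}
\|(L_k-i\tau)^{-1}F\|&\les T(1+|\tau|w_{n+2})^{-1/\sigma}\|F\|,\label{res}\\
\|z\nabla L_k^{-1}F\|&\les TN^\eta r^{-1}\|F\|.\label{gain}
\end{align}
If $F$ is supported in $\cT_{n+1}$, then $\|L_n^{-1}F\|\les w_{n+1}\|F\|$.
\end{lem}

\begin{proof}
We treat each coefficient of $z$ separately. Let $u=(L_k-i\tau)^{-1}F$. Since $\p^\al$ commutes with $L_k$, integration along the lines of $L_k$ gives
\begin{equation}\label{int}
[u]_\al\le\frac T{\max(1,|\al|)}[F]_\al.
\end{equation}
Together with \eqref{der} this proves \eqref{gain}. It also proves \eqref{res} when $|\tau|w_{n+2}\les1$.

For larger $|\tau|$ we use \eqref{int} only for $|\al|\ge p$, where $p$ is an integer to be chosen. For $|\al|<p$ the equation gives
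\[
|\tau|[u]_\al\le[F]_\al+Cp^\sigma w_{n+2}^{-1}\sum_i[u]_{\al+1_i}.
\]
Summing over $\al$, we get
\[
\|u\|\le\Big(\frac1{|\tau|}+\frac Tp\Big)\|F\|+\frac{Cp^\sigma}{|\tau|w_{n+2}}\|u\|.
\]
Take $p$ to be a small multiple of $(|\tau|w_{n+2})^{1/\sigma}$ and absorb the last term. This proves \eqref{res}. The final claim follows from the crossing time in Lemma \ref{geom}.
\end{proof}

\subsection{High-frequency estimates}
Define $|\xi+zD|^{-\nu}$ on $\cA_{w_{n+1}}$ by its Taylor series in $zD$. This is a differential operator, so it preserves supports.

\begin{lem}\label{high}
Let $|\xi|\gtrsim\lam_n$ and $u\in\cA_{w_{n+1}}$. Then
\[
\big\||\xi+zD|^{-\nu}u-|\xi|^{-\nu}u\big\|\le K^C\Lam^{-\mu}|\xi|^{-\nu}\|u\|.
\]
If $u$ is supported in $|x|\le1$, then
\[
\big|\p_x^\al\big(\ul{|\xi+zD|^{-\nu}u}-|\xi+D|^{-\nu}\ul u\big)\big|\le\lam^{C_\al}2^{-N}\|u\|.
\]
\end{lem}

\begin{proof}
The Taylor coefficients of order $q$ of $\xi'\mapsto|\xi+\xi'|^{-\nu}$ are $O(|\xi|^{-\nu}(C/|\xi|)^q)$. By Lemma \ref{alg} the norm of $zD/|\xi|$ is at most $K^CN/\Lam$. This gives the first bound.

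For all real $\xi'$, the Taylor remainder after degree $q$ is bounded by
\[
C\big(|\xi|^{-\nu}+|\xi+\xi'|^{-\nu}\big)\big(C|\xi'|/|\xi|\big)^{q+1}.
\]
Up to sign, the difference to be estimated is the sum over $q$ of the remainder after degree $N-q$, applied to $u_q$. By \eqref{der}, for $i=1,2$,
\[
\big\|(C\p_i/|\xi|)^{N+1-q}u_q\big\|_{\rho/2}\le2^{q-N}\|u_q\|_{\rho^{(q)}}.
\]
The function on the left is supported in $|x|\le1$. So its Fourier transform is bounded by $\lam^{C_\al}\langle\xi'\rangle^{-|\al|-3}$ times the right-hand side. Since $|\xi+\xi'|^{-\nu}$ is locally integrable, Fourier inversion finishes the proof.
\end{proof}

\subsection{Low-frequency estimates}
The second part of the next lemma says that an oscillating density creates a slowly varying potential away from its support.

\begin{lem}\label{low}
Let $u$ be supported, at each time, in a disc of radius $C\ell$. Let $\vp=\xi\cdot x-\tau t$.

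\noindent{\rm(i)} We have $\|e^{-i\vp}|D|^{-\nu}(e^{i\vp}u)\|_\rho\les\ell^\nu\|u\|_\rho$.

\noindent{\rm(ii)} Let $\mathcal O$ be a set which at each time has distance at least $d$ from $\operatorname{supp}u$. If $r,r'\le d$ and $4\rho_0|\tau|\le r|\xi|$, then
\[
\big\||D|^{-\nu}(e^{i\vp}u)\big\|_{(\rho_0,r')}\les d^{-\gamma}\ell^2\|u\|_{(\rho_0,r)},
\]
where the norm on the left is taken on $\mathcal O$.
\end{lem}

\begin{proof}
The operator in (i) is a convolution with a kernel of modulus $C|x|^{-\gamma}$, and $\gamma=2-\nu$. This proves (i).

The function in (ii) is $Ce^{-i\tau t}I$, where
\[
I(t,x)=\int|x-x'|^{-\gamma}e^{i\xi\cdot x'}u(t,x')\,dx'.
\]
Let $\mathsf E(y)=\sum_qy^q/q!^\sigma$, and assume $|\xi_1|\ge|\xi_2|$. For $|x|\ge d$ we have $|\p^\al|x|^{-\gamma}|\le C^{|\al|+1}\al!\,d^{-\gamma-|\al|}$. Since $\sigma>1$, the Gevrey norm of the kernel in $(x,x')$, with radii $r'$ and $r$, is $O(d^{-\gamma})$. Integrate by parts $q$ times in $x_1'$, multiply by $(r/e)^q/q!^\sigma$, and sum over $q$. We obtain
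\[
\mathsf E(r|\xi_1|/e)\,\|I\|_{(\rho_0,r')}\les d^{-\gamma}\ell^2\|u\|_{(\rho_0,r)}.
\]
The norm of $e^{-i\tau t}$ is at most $\mathsf E(\rho_0|\tau|)\le\mathsf E(r|\xi_1|/e)$, because $e\sqrt2<4$.
\end{proof}

\subsection{Amplification estimates}
Define a linear map on rows by
\[
\sN(X)a=\big((X,1)\wedge a\big)(X,1).
\]
Let $f$ solve $f''=\Gam^2g_1^2f$ on $[-5,0]$, with $f'(-5)=0$ and $f(0)=1$. It is positive, nondecreasing and convex, and it is constant on $[-5,-2]$. We write $\|\cdot\|_f$ for the norm of $\cA_{w_{n+1}}$ with weight $f(t/\ell_n)$.

\begin{lem}\label{ampl}
Let $0\le\vartheta\le1$.

\noindent{\rm(i)} For some $c_1>0$ we have $f(-5)\le e^{-c_1\Gam}$. Also $\int\Gam^2g_1^2f^2\,dX\gtrsim\Gam^{-2}$.

\noindent{\rm(ii)} The propagator of $a'=\vartheta\Gam^2g_1^2\sN a$ from $X'$ to $X\ge X'$ has norm at most $\Gam^Cf(X)/f(X')$.

\noindent{\rm(iii)} Let $S(t,x)$ be a linear map on rows such that
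\[
\big\|\ell_nS-\vartheta\Gam^2(g_1^2\sN)(t/\ell_n)\big\|\le\ve^{1/3}\quad\text{on }\cT_{n+1}.
\]
Let $F$ be supported in $\cT_{n+1}$, and let $(L_{n+1}-S)a=F$ with $a=0$ near $t_n$. Then
\[
\|a\|_f+T\|L_{n+1}a\|_f\le\Gam^CT\|F\|_f.
\]
\end{lem}

\begin{proof}
(i) The first bound holds because $g_1^2$ is bounded below on some interval. Convexity then gives $\int\Gam^2g_1^2f=f'(0)\ge\frac1{10}$. The second bound follows by the Cauchy--Schwarz inequality.

(ii) The function $y=(X,1)\wedge a=Xa_2-a_1$ satisfies $y'=a_2$ and $y''=\vartheta\Gam^2g_1^2y$. The fundamental matrix of the last equation has nonnegative entries which increase with $\vartheta$, so we may take $\vartheta=1$. The solution with data $(1,0)$ at $X'$ is at most $f(X)/f(X')$, because $f'\ge0$. The solution with data $(0,1)$ is at most five times as large. Their derivatives are bounded by integrating the equation.

(iii) Let $S_*=\ell_n^{-1}\vartheta\Gam^2(g_1^2\sN)(t/\ell_n)$. Then
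\[
(L_{n+1}-S_*)\p^\al a=\p^\al F+\p^\al((S-S_*)a)+[\p^\al,S_*]a,
\]
and $\ell_n\sum_{\al\ne0}[S_*]_\al\les\Gam^2w_{n+2}/\ell_n\le\ve$. Apply (ii) along the lines of $L_{n+1}$ and sum over $|\al|\le p$. The last two terms come with a factor $\Gam^C\ve^{1/3}$ and are absorbed. Now let $p\to\infty$. The bound for $L_{n+1}a$ follows from the equation.
\end{proof}

\section{Proof of Theorem \ref{mainthm}}

We first describe the configuration which reproduces itself. A \emph{state of level $n$} is a function on $[t_n,0]\times\R^2$ of the form
\[
U=\sum_{k=n_0}^n\ \sum_{j\text{ odd}}e^{ij\vp_k}\big(e_ka_j^k+Je_kb_j^k\big).
\]
The rows $a_j^k,b_j^k$ are supported in $\cT_k$, and replacing $j$ by $-j$ conjugates them. With $r_k=6^{k-n}w_{k+1}$ and $\rho=(w_{n+2},r_k)$ we require
\begin{equation}\label{S1}
\sum_j2^{|j|}\big(|a_j^k|_\rho+h_k^{-1}|b_j^k|_\rho\big)\le B_nA_k\qquad(n_0\le k\le n).
\end{equation}
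With $\rho=(w_{n+2},w_n/6)$ we also require
\begin{equation}\label{S2}
|a_1^n-A_n\Phi_n|_\rho\le\ve_n^{1/2}A_n,\qquad
\sum_{|j|\ge3}2^{|j|}|a_j^n|_\rho\le\ve_n^{7/4}A_n.
\end{equation}

The next packet is first created by a tiny force, which is built from the column
\[
F_{n+1}=2\zeta_n'(t)\cos(\vp_{n+1})\,g(X_{n+1},Y_{n+1})\,e_{n+1}.
\]
The following proposition is the main step. It is proved in Section \ref{sec-prop}.

\begin{prop}\label{step}
Let $U$ be a state of level $n$. There are a smooth real matrix function $U'$ on $[t_n,0]\times\R^2$, equal to $U$ near $t=t_n$, a matrix $G\in SL(2,\R)$ with $|G|\le\ve_n^{-1}$, and a real row $\bv$ with $|\bv|\le\exp(-c_12^{n-1})$, such that the following holds.

\noindent{\rm(i)} The restriction of $U'G^{-1}$ to $[t_{n+1},0]$ is a state of level $n+1$.

\noindent{\rm(ii)} $\cE(U')-(1-\zeta_n)\cE(U)-F_{n+1}\bv$ is $n$-negligible.

\noindent{\rm(iii)} $U'$ is supported in $\bigcup_{k\le n+1}\cT_k$. On $\cT_{n+1}\cap\{t<-3\ell_n\}$ its rows are multiples of $\bv$. On $\cT_n\setminus\cT_{n+1}$,
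\[
U'=2A_n\cos(\vp_n)e_n\Phi_n+O(\ve_n^{1/2}A_n).
\]

\noindent{\rm(iv)} We have $|\p^\al U'|\le\lam_n^{C_\al}$ and $\|U'(t)\|_{L^{4/\nu}}^2\le K^C\Lam^\nu/\ell_n$. On $\cT_k$ with $k<n$ we have $|\p_x^\al U'|\le C_{k,\al}B_n^2$.

\noindent{\rm(v)} On each $\Omega_k$ with $k>n$ we have $|M[U']|_\rho\le K^C\Lam^\nu/\ell_n$, where both radii equal $w_{n+2}/6$.
\end{prop}

Start with the state $2A_{n_0}\cos(\vp_{n_0})e_{n_0}\Phi_{n_0}$ of level $n_0$ and iterate. This gives $U_n'$, $G_n$ and $\bv_n$ for all $n\ge n_0$. Let $H_{n_0}=I$ and $H_{n+1}=G_nH_n$, so that $|H_n^{\pm1}|\le B_n$. Define
\[
\widetilde U=U_n'H_n\quad\text{on }I_n:=[t_n,t_{n+1}],\qquad \widetilde\bv_{n+1}=\bv_nH_n.
\]
Then $\widetilde U$ is smooth for $t_{n_0}\le t<0$. For $n>n_0$ we use (ii) at the levels $n$ and $n-1$. Since $\zeta_{n-1}=1$ on $I_n$, we find that
\begin{equation}\label{forced}
\cE(\widetilde U)-F_{n+1}\widetilde\bv_{n+1}\quad\text{is $(n-1)$-negligible on }I_n.
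\end{equation}

The next lemma trades each force for a wave which is present from the start.

\begin{lem}\label{seed}
For $k\ge n_0+2$ there is a smooth real column $\chi_k$ on $[t_{n_0+1},0]\times\R^2$, supported in $\Omega_k$, such that $|\p^\al\chi_k|\le\lam_k^{C_\al}$ and
\[
\cD\chi_k-M[\widetilde U]J\chi_k+F_k\quad\text{is $k$-negligible.}
\]
\end{lem}

We now deduce the theorem from these two results. For $t_{n_0+1}\le t<0$ put
\[
U^a=\widetilde U+\sum_{k\ge n_0+2}\chi_k\widetilde\bv_k.
\]
Since $\log\lam_k=o(2^k)$, the series converges in $C^\infty$, and its sum tends to zero as $n_0\to\infty$.

The sectors are disjoint. The tubes of index less than $k$ avoid $\Omega_k$, and the packets of index greater than $k$ appear only after $\Omega_k$ has ended. By Proposition \ref{step}(iii), the rows of both $\widetilde U$ and $U^a$ are therefore multiples of $\widetilde\bv_k$ on $\Omega_k$. Hence
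\[
\det U^a=\det\widetilde U\quad\text{everywhere.}
\]
It follows from \eqref{forced} and Lemma \ref{seed} that $\cE(U^a)$ is $(n-1)$-negligible on $I_n$.

\smallskip
\noindent\emph{The exact solution.}
Let $U=U^a+Z$ solve \eqref{realeq}. Then
\[
\cD Z-M[U^a]JZ=\big(M[U^a+Z]-M[U^a]\big)J(U^a+Z)-\cE(U^a).
\]
The matrix $M[U^a]J$ is antisymmetric. The H\"older and Hardy--Littlewood--Sobolev inequalities give
\[
\big\||U^a|\,|D|^{-\nu}(|U^a||Z|)\big\|_{L^2}\les\|U^a\|_{L^{4/\nu}}^2\|Z\|_{L^2}.
\]
Fix an integer $p\ge2$. On $I_n$ let $y=\sum_{|\al|\le p}\Theta^{-|\al|}\|\p_x^\al Z\|_{L^2}$, where $\Theta$ is a large power of $\lam_n$ depending on $p$. In the energy estimate, the linear terms with a derivative on $U^a$ or $M[U^a]$ gain a factor $\Theta^{-1}$. By Proposition \ref{step}(iv) we obtain
\[
|y'|\le K^C\Lam^\nu\ell_n^{-1}y+\lam_n^{C_p}\big(y^2+y^3+2^{-N_{n-1}}\big).
\]
Now $|I_n|\le5\ell_n$ and $K^C\Lam^\nu\ll N_{n-1}\ll N_n$. By Gronwall's inequality and continuity there is $n(p)$, independent of $n_0$, such that for $n\ge n(p)$
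\begin{equation}\label{back}
\|Z(t_{n+1})\|_{H^p}\le2^{-N_n/2}\quad\Longrightarrow\quad\sup_{I_n}\|Z\|_{H^p}\le2^{-N_{n-1}/2}.
\end{equation}

Take $n_0\ge n(2)$. For large $n'$ solve \eqref{realeq} backward from the datum $U^a(t_{n'})$. By \eqref{back} these solutions exist down to the time $t_{n_0+1}$. They are supported in $|x|\les\ell_{n_0}$. By compactness a subsequence converges to a solution $U$ on $[t_{n_0+1},0)$, and
\begin{equation}\label{close}
\sup_{I_n}\|U-U^a\|_{H^p}\le2^{-N_{n-1}/2}\qquad(n>n_0,\ n\ge n(p)).
\end{equation}
Persistence of regularity shows that $U(t_{n_0+1})\in C_c^\infty$. We take this as the initial datum and translate time.

\smallskip
\noindent\emph{Size of the datum.}
At the time $t_{n_0+1}$, the function $\widetilde U$ consists of two packets. With $n=n_0$, the bound \eqref{S1} gives $|\widetilde U|+\lam^{-1}|\nabla\widetilde U|\le K^CA_n$, on a support of area at most $K^Cw_n^2$. Hence
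\[
\|\widetilde U(t_{n_0+1})\|_{H^s}^2\le K^C\lam^{2s}A_n^2w_n^2\le K^C\lam^{2s+\nu-1+\eta}.
\]
Since $2s<1-\nu$, this tends to zero as $n_0\to\infty$ if $\eta$ is small. So do the remaining part of the datum, the radius of its support and $|t_{n_0+1}|$.

\smallskip
\noindent\emph{Blow-up.}
Let $t\in I_n$. At this time $\cT_{n+1}$ has area $o(\ell_nw_n)$. Proposition \ref{step}(iii) and \eqref{close} give
\[
\|U(t)\|_{L^{4/(1+\nu)}}^2\gtrsim B^{-2}A_n^2(\ell_nw_n)^{\frac{1+\nu}2}\ge K^{-C}\Lam^\nu\ge\lam_n^{\eta\nu/2}.
\]
Since $|t|\ge\lam_n^{-1}$ and $1+\nu=3-\gamma$, this is the stated lower bound. The bound in $\dot H^{(\gamma-1)/2}$ follows from Sobolev's inequality.

Finally, fix $R>0$. For $t$ near $0$ the region $|x|\ge R$ meets no sector and only a fixed finite set of tubes. So $|\p_x^\al U|\le C_{R,\al}B_n^3$ there, for $t\in I_n$. With charge conservation this gives $|\p_x^\al M[U]|\le C_{R,\al}B_n^6$ for $|x|\ge2R$. As $\sum\ell_nB_n^9<\infty$, the equation shows that $\p_x^\al U(t)$ converges uniformly on $|x|\ge2R$ as $t\uparrow0$. This proves Theorem \ref{mainthm}.

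\subsection{Proof of Lemma \ref{seed}}
In this proof an omitted index is $k$, and $\theta=k^{-3}$. Let $\varrho$ be a cut-off function supported in the unit disc and equal to $1$ on the disc of radius $\frac12$. For $i=1,2$ put $\varrho_i=\varrho\big(i(x-\om t)/(\theta|t|)\big)$, and let $M_1=\varrho_1M[\widetilde U]$. On $[t_{n_0},-4\ell_{k-1}]$ solve
\begin{equation}\label{Psi}
\big(\cD+i\lam(Q\cdot\om-1)-M_1J\big)\Psi=-\zeta_{k-1}'\,g(X_k,Y_k)\,e_k
\end{equation}
backward from zero final data. Extend $\Psi$ by zero to later times. It is smooth and supported in $|x|\le2|t|$.

The zero order terms in \eqref{Psi} are skew-Hermitian. Let $r=w_{k+1}/6$. By Proposition \ref{step}(v), $|M_1|_{(r,r)}\le K_n^C\Lam_n^\nu/\ell_n$ on each $I_n$ with $n<k$. Energy estimates for the space-time derivatives of $\Psi$ give
\begin{equation}\label{Psibd}
|\p^\al\Psi|\le\lam^{C_\al},\qquad
\sum_\al\frac{r^{|\al|}}{\al!^\sigma}\|\p^\al\Psi(t)\|_{L^2}\le\exp(K^C\Lam^\nu)\le e^N.
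\end{equation}
The first bound follows by induction on $|\al|$ and Sobolev's inequality. The second follows by Gronwall's inequality.

Set $\chi_k=2\operatorname{Re}(e^{i\vp_k}\varrho_2\Psi)$. We have $\varrho_2=1$ on the support of the source, and $\varrho_1=1$ on the support of $\varrho_2$. So the error in the lemma is
\[
E=2\operatorname{Re}\big(e^{i\vp_k}(\cD\varrho_2)\Psi\big).
\]
It suffices to prove that
\begin{equation}\label{goal}
\|E\|_{L^2([t_*,t_*/2]\times\R^2)}\le\lam^Ce^{-2N}\qquad\text{for }t_{n_0+1}\le t_*\le-4\ell_{k-1}.
\end{equation}
Indeed, interpolation with the first bound in \eqref{Psibd} then shows that $E$ is $k$-negligible.

At each point of $\operatorname{supp}E$, one of the four signed coordinate vectors $\mathbf n$ satisfies $\mathbf n\cdot(x-\om t)\ge\theta|t|/6$. Fix $\mathbf n$ and put
\[
\phi=\varsigma\Big(\mathbf n\cdot(x-\om t)+\frac{\theta t}{12}\Big),\qquad\varsigma=\frac{48N}{\theta|t_*|}.
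\]
Then $\phi\ge2N$ at those points when $t\le t_*/2$, and $\phi\le0$ on the support of the source. Let $\widetilde\zeta(t)$ be a rescaled nondecreasing cut-off function, equal to $0$ for $t\le2t_*$ and to $1$ for $t\ge t_*$. Put $\Psi_*=\widetilde\zeta\Psi$. Multiplying the local charge identity for \eqref{Psi} by $\widetilde\zeta^2e^{2\phi}$ and integrating, we get
\begin{equation}\label{wen}
\iint e^{2\phi}\Big\{\widetilde\zeta\widetilde\zeta'|\Psi|^2+\frac{\varsigma\theta}{12}|\Psi_*|^2+\varsigma\big\langle\mathbf n\cdot(Q-\om)\Psi_*,\Psi_*\big\rangle\Big\}\le\lam^C.
\end{equation}

The last quadratic form vanishes on $e_k$. The $Je_k$ component of \eqref{Psi} gives $2\lam|Je_k\cdot\Psi|\le|\cD\Psi|+|M_1||\Psi|$. Thus the third term in the braces has modulus at most
\begin{equation}\label{bad}
\frac{C\varsigma}\lam\Big(\widetilde\zeta\widetilde\zeta'|\Psi|^2+|M_1||\Psi_*|^2+|\Psi_*||\nabla_{t,x}\Psi_*|\Big).
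\end{equation}
The first two contributions are absorbed in \eqref{wen}, because $\varsigma+|M_1|\le K^CN\Lam^{-1}\lam\ll\theta\lam$.

For the last one, note that $e^\phi\p_ie^{-\phi}$ has constant coefficients. By Plancherel's theorem in $(t,x)$ and H\"older's inequality,
\[
\|e^\phi\p_i\Psi_*\|_{L^2}\le\Theta\|e^\phi\Psi_*\|_{L^2}+\Theta^{1-p}\|e^\phi\p_i^p\Psi_*\|_{L^2}
\]
for every integer $p\ge1$ and every $\Theta>0$. On $\operatorname{supp}\Psi_*$ we have $\phi\le CN/\theta$. Take $p$ to be a large multiple of $N/\theta$, and $\Theta=ep^\sigma/r$. By \eqref{Psibd} the last term is then at most $\Theta$. Moreover, $\Theta/\lam\le K^CN/\Lam\ll\theta$. So the rest of \eqref{bad} is absorbed too, and $\|e^\phi\Psi_*\|_{L^2}\le\lam^C$. This proves \eqref{goal}. \qed

\section{Proof of Proposition \ref{step}}\label{sec-prop}

This section has four parts. We first solve the linear equation for the amplified packet and choose $G$ and $\bv$. We then write the equations for all profiles and solve them by contraction. Finally we set $z=1$. Throughout, $\zeta=\zeta_n$, and $u^\circ$ is the collection of profiles of the given state $U$.

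\subsection{The linear collision}
Let $a_1^{\circ}$ be the profile $a_1^n$ of $U$, and put
\[
P(t,x)=\int\zeta'(t')\,a_1^\circ\big(t',x-\om_n(t-t')\big)\,dt'.
\]
This is a function of $x-\om_nt$, and it equals $L_n^{-1}(\zeta'a_1^\circ)$ for $t\ge-4\ell_n$. By \eqref{S2}, $P-A_n\Phi_n$ has spatial Gevrey norm at most $\ve^{1/2}A_n$ with radius $w_n/6$. Define
\[
Sa=\kappa_n^2\lam_{n+1}^{-\nu}\big\{(P\wedge a)\overline P+(\overline P\wedge a)P\big\},\qquad S=\ell_n^{-1}\sS(X_n,Y_n).
\]
The map $S$ is real and has trace zero. By \eqref{amp},
\begin{equation}\label{Sid}
\sS(X,0)=\Gam^2g_1^2\sN+O(\Gam^2\ve^{1/2}),\qquad
\p_Y\sS(X,0)=2\Gam^2g_1^2\sN+O(\Gam^2\ve^{1/2}).
\end{equation}

On $\cT_{n+1}$ we have $x-\om_nt=td_n+w_n\ve X_{n+1}d_{n+1}+O(w_{n+1})$. Taylor's formula gives
\begin{equation}\label{Stay}
\ell_nS=\sS(t/\ell_n,0)+\ve X_{n+1}\p_Y\sS(t/\ell_n,0)+O(\Gam^2\ve^2)\quad\text{on }\cT_{n+1}.
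\end{equation}
Formula \eqref{Stay}, and \eqref{Sid} with $X=t/\ell_n$, also hold in the norm of $\cA_{w_{n+1}}$ on $\cT_{n+1}$. Indeed, all functions in them have Gevrey radius $\gtrsim\ell_{n+1}$ in $(t,x)$. So the terms with $\al\ne0$ contribute $O(\Gam^2w_{n+1}/\ell_{n+1})$, which is less than $\ve^2$. In particular, Lemma \ref{ampl}(iii) applies to $\vartheta S$ and to $S_0=\ell_n^{-1}\sS(t/\ell_n,0)$.

Define real rows $y_0,y_1$ on $[-5,0]$ by
\begin{align*}
y_0'&=\sS(X,0)y_0,& y_0(-5)&=(-f(-5),0),\\
y_1'&=\sS(X,0)y_1+\p_Y\sS(X,0)y_0,& y_1(-5)&=0.
\end{align*}
They are constant on $[-5,-2]$ and on $[-1,0]$. Lemma \ref{ampl}(ii) and \eqref{Sid} give
\[
|y_0|+|y_1|\le\Gam^Cf,\qquad (X,1)\wedge y_0=f+O(\Gam^C\ve^{1/2}).
\]
Since $\sS$ has trace zero,
\[
(y_1\wedge y_0)'=\big(\p_Y\sS(X,0)y_0\big)\wedge y_0=2\Gam^2g_1^2f^2+O(\Gam^C\ve^{1/2}).
\]
Let $G_0$ be the matrix with rows $\ve y_1(0)$ and $y_0(0)$. Lemma \ref{ampl}(i) now shows that
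\[
\Gam^{-C}\ve\le\det G_0\le\Gam^C\ve.
\]
The positive sign of this determinant is what allows the process to repeat. We set
\[
G=\frac{G_0}{\sqrt{\det G_0}},\qquad \widehat A=\frac{A_{n+1}}{\sqrt{\det G_0}},\qquad \bv=\widehat A\,y_0(-5).
\]
Then
\begin{equation}\label{Gbd}
|G^{\pm1}|\le\Gam^C\ve^{-1/2},\qquad A_{n+1}\le\widehat A\le\Gam^C\ve^{-1/2}A_{n+1},
\end{equation}
and $|\bv|\le\widehat Ae^{-c_1\Gam}\le e^{-c_1\Gam/2}$.

Write $g=g(X_{n+1},Y_{n+1})$, and let $a_*$ be the forward solution of $(L_{n+1}-S)a_*=\zeta'g\bv$. The functions $\mathsf y_0=\zeta g\,y_0(t/\ell_n)$ and $\mathsf y_1=\zeta gX_{n+1}y_1(t/\ell_n)$ solve
\[
(L_{n+1}-S_0)\mathsf y_0=\zeta'g\,y_0(-5),\qquad
(L_{n+1}-S_0)\mathsf y_1=\ell_n^{-1}X_{n+1}\p_Y\sS(t/\ell_n,0)\mathsf y_0.
\]
By Lemma \ref{ampl}(iii), $\|\mathsf y_0\|_f+\|\mathsf y_1\|_f\le\Gam^C$. By \eqref{Stay} and the same lemma,
\begin{equation}\label{lin}
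\|a_*-\widehat A(\mathsf y_0+\ve\mathsf y_1)\|_f\le\Gam^C\ve^2\widehat A.
\end{equation}
Finally, our choice of $G$ gives
\begin{equation}\label{copy}
\widehat A(\mathsf y_0+\ve\mathsf y_1)=A_{n+1}\Phi_{n+1}G\qquad\text{for }t\ge-\ell_n.
\end{equation}

\subsection{The profile equations}
The unknown $u$ consists of the following profiles.
\begin{itemize}
\item For $n_0\le k\le n+1$ and odd $j$, a matrix $u_j^k=e_ka_j^k+Je_kb_j^k\in\cA_{r_k}$ supported in $\cT_k$. Here $r_k$ is as in \eqref{S1}, and $r_{n+1}:=r_n=w_{n+1}$.
\item For $jl\ne0$ with $j+l$ odd, a \emph{mixed} profile $u_{j,l}\in\cA_{r_n}$ supported in $\cT_n\cap\cT_{n+1}$.
\end{itemize}
We put $u_{j,0}=u_j^n$ and $u_{0,l}=u_l^{n+1}$. Reversing the signs of the lower indices is required to conjugate the profiles. The collection $u$ represents the real function
\begin{equation}\label{rep}
\sum_{k<n}\sum_je^{ij\vp_k}\,\ul{u_j^k}+\sum_{j,l}e^{i(j\vp_n+l\vp_{n+1})}\,\ul{u_{j,l}}.
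\end{equation}

The norm of a family is the sum of the norms of its members, with the factors $2^{|j|}$ or $2^{|j|+|l|}$. Members with $l\ne0$ are measured in $\|\cdot\|_f$. Products are convolutions in the indices. If a sum of indices is nonzero, then one of them is nonzero. Since $f\le1$, products therefore respect these norms. They also respect the rule that a member is supported in $\cT_n$ if $j\ne0$, and in $\cT_{n+1}$ if $l\ne0$.

Write $j\vp_n+l\vp_{n+1}=\xi_{j,l}\cdot x-\tau_{j,l}t$. Then
\begin{gather*}
|\tau_{j,l}|\les|\xi_{j,l}|\sim|j|\lam_n+|l|\lam_{n+1},\\
\tau_{j,l}^2-|\xi_{j,l}|^2=2jl\lam_n\lam_{n+1}(1-\om_n\cdot\om_{n+1}).
\end{gather*}
Hence
\begin{equation}\label{ell}
|(Q\cdot\xi_{j,l}-\tau_{j,l})^{-1}|\les\lam_n^{-1}\qquad(jl\ne0).
\end{equation}

For $k<n$ let $\Sigma_j^k$ be the coefficients of $\det\sum_je^{ij\vp_k}u_j^k$. Let $\Sigma_{j,l}$ be those of $\det\sum_{j,l}e^{i(j\vp_n+l\vp_{n+1})}u_{j,l}$. Put
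\[
W^k=\sum_j|D|^{-\nu}\big(e^{ij\vp_k}\Sigma_j^k\big)\quad(k<n),\qquad W^n=|D|^{-\nu}\Sigma_{0,0}.
\]
The potential felt by the packet $k<n$ has the coefficients
\[
M_j^k=e^{-ij\vp_k}|D|^{-\nu}\big(e^{ij\vp_k}\Sigma_j^k\big)+\delta_{j0}\Big(m+\sum_{k'\le n,\ k'\ne k}W^{k'}\Big).
\]
The potential felt by the colliding pair has the coefficients
\[
M_{0,0}=m+\sum_{k\le n}W^k,\qquad M_{j,l}=|\xi_{j,l}+zD|^{-\nu}\Sigma_{j,l}\quad\text{for }(j,l)\ne(0,0).
\]
Let $\cN(u)$ consist of the products of $(M_j^k)$ with $(Ju_j^k)$ for $k<n$, and of the product of $(M_{j,l})$ with $(Ju_{j,l})$. The potentials have even total index. So $\cN(u)$ has the same indices and supports as $u$.

In accordance with \eqref{comp}, let $\cP$ act on $(a_j^k,b_j^k)$ by
\[
(a,b)\mapsto\big(L_ka+z\p_\perp b,\ (L_k-2ij\lam_k)b-2z\p_\parallel b+z\p_\perp a\big),
\]
and on the mixed profiles by $z\cD+i(Q\cdot\xi_{j,l}-\tau_{j,l})$. Let $u^{\rm s}$ be the collection whose only nonzero entries are $a_{\pm1}^{n+1}=g\bv$. We look for $u=(1-\zeta)u^\circ+v$, where $v=0$ for $t\le-\frac92\ell_n$ and
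\begin{equation}\label{prof}
\cP v=\zeta'(u^\circ+u^{\rm s})+\cN(u)-(1-\zeta)\cN(u^\circ).
\end{equation}

Define $\cP_0$ by deleting from $\cP$ the terms with a factor $z$, and by replacing $L_{n+1}a_l^{n+1}$ with $(L_{n+1}-|l|^{-\nu}S)a_l^{n+1}$. Let $v^0=\cP_0^{-1}\zeta'(u^\circ+u^{\rm s})$. Its entries $a_{\pm1}^{n+1}$ equal $a_*$, and its other entries with $l\neq0$ vanish. Equation \eqref{prof} reads
\begin{equation}\label{fix}
v-v^0=\mathcal H(v):=\cP_0^{-1}\big\{(\cP_0-\cP)v+\cN(u)-(1-\zeta)\cN(u^\circ)\big\}.
\end{equation}

\subsection{Contraction}
For the components $a^k$ of $v$ we use the stronger norm
\[
\|a^k\|_*=\|a^k\|+w_{n+1}\|L_ka^k\|.
\]
Let $\|v\|_{\mathcal X}$ be the largest of the quantities
\[
\frac{\|a^k\|_*}{A_k}\ \ (k<n),\qquad \frac{\|a^n\|_*}{\ve^5A_n},\qquad \frac{\|a^{n+1}\|_*}{\ve^3\widehat A},\qquad
\frac{\|b^k\|}{h_kA_k}\ \ (k\le n+1),\qquad \frac{\|v^{\rm mix}\|}{hA_n},
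\]
where $v^{\rm mix}$ is the family of mixed profiles. We claim that
\begin{equation}\label{claim}
\|v-v^0\|_{\mathcal X}\le2\quad\Longrightarrow\quad\|\mathcal H(v)\|_{\mathcal X}\le\ve^{1/3}.
\end{equation}
The map $\mathcal H$ is a polynomial of degree three. By restricting it to lines, we see from \eqref{claim} that its derivative is $O(\ve^{1/3})$ on $\|v-v^0\|_{\mathcal X}\le1$. So \eqref{fix} has a solution in that ball.

Let $v$ be as in \eqref{claim}. By \eqref{S1}, \eqref{S2}, \eqref{res} and \eqref{lin}, the components of $v$, $u$ and $u^\circ$ satisfy
\begin{equation}\label{size}
\begin{gathered}
\|a^k\|+h_k^{-1}\|b^k\|\les BA_k,\qquad \|a^n\|\les A_n,\\
\|a^{n+1}\|\le\Gam^C\widehat A,\qquad \|(a_j^n)_{|j|\ge3}\|\les\ve^{7/4}A_n.
\end{gathered}
\end{equation}
For $v$ the same bounds hold with $\|a^k\|_*$.

On the $a$-components, $\cP_0^{-1}$ maps $\|\cdot\|$ to $\|\cdot\|_*$ with norm at most $\Gam^CT$. On the mixed components its norm is $O(\lam^{-1})$, by \eqref{ell}. Let $R_k$ be its norm on $b^k$. Since $\lam_kw_{n+2}\le\Lam^2$ and $1-1/\sigma\le\eta$, estimate \eqref{res} gives $R_k\les\min(T,K^C/\lam_k)$. It follows that, for all $k\le n+1$,
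\begin{equation}\label{star}
\frac{R_k}{r_k}\le\frac{K^C}\Lam,\qquad \frac{Th_k}{r_k}\le K^Ch,\qquad h\le Kh_k.
\end{equation}
Indeed, if $\lam_k\ge\lam/\Lam$, then $\Lam_k\ge\Lam/K$. In this case $\lam_kr_k\ge K^{-C}\Lam$, $h_k\le Kh$ and $T/r_k\le K^C$. If $\lam_k<\lam/\Lam$, then $w_k\ge w_n\Lam/K$, and so $T/r_k\le K^C/\Lam$. The last inequality in \eqref{star} is immediate. Thus recent packets are controlled by their oscillation, and older ones by the shortness of the remaining time.

\subsubsection{Estimates for the terms with a factor $z$}
By \eqref{gain}, $\|z\nabla a^k\|\le K^Cr_k^{-1}\|a^k\|_*$. We use this together with Lemma \ref{alg}, \eqref{size} and \eqref{star}. The contribution of $z\p_\perp b^k$ to the $a^k$-component of $\mathcal H$ is at most
\[
K^C\,T\frac N{r_k}h_kA_k\le K^CNh\,A_k\le K^C\Lam^{-\mu}A_k.
\]
The contribution of $z\p_\perp a^k$ and $z\p_\parallel b^k$ to the $b^k$-component is at most
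\[
K^C\frac{R_k}{r_k}(1+Nh_k)A_k\le K^C\Lam^{-\mu}h_kA_k.
\]
The contribution of $z\cD v^{\rm mix}$ is at most $K^CN\Lam^{-1}hA_n$. All these terms are $O(K^C\Lam^{-\mu})$ in $\mathcal X$.

\subsubsection{Estimates for $M^k$ and $M_{0,0}$}
By \eqref{null} and \eqref{amp2},
\[
\|\Sigma^k\|\les B^2h_kA_k^2\le B^2\ell_k^{-1-\nu}\qquad(k<n).
\]
For the pair, \eqref{null} gives
\begin{equation}\label{Sig}
\Sigma_{j,l}=\kappa_n\,a_j^n\wedge a_l^{n+1}+\Sigma_{j,l}',\qquad \|\Sigma'\|\le K^ChA_n^2.
\end{equation}
Here the first term is present only when $j$ and $l$ are both odd. Every term of $\Sigma'$ contains a $b$-component or a mixed profile. In particular, $\|\Sigma_{0,0}\|\le\ell_n^{-1-\nu}$.

We apply Lemma \ref{low} to each coefficient of $z$, counting $\cT_n\cup\cT_{n+1}$ as one set of index $n$. By Lemma \ref{geom}, the sets of indices $k\ne k'$ have distance $d\gtrsim n^{-2}\max(\ell_k,\ell_{k'})$ for $t\geq t_n$. This exceeds $r_k$ and $r_{k'}$. On the set of index $k$ we obtain
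\[
\|W^{k'}\|\les B^2d^{-\gamma}\ell_{k'}^{\gamma-1}\les n^4B^2\ell_k^{-1}.
\]
Lemma \ref{low}(i) gives the same bound for the self-interaction. Therefore
\begin{equation}\label{slow}
\|M^k\|\le K/\ell_k\ \text{ on }\cT_k,\qquad \|M_{0,0}\|\le K/\ell_n\ \text{ on }\cT_n\cup\cT_{n+1}.
\end{equation}
Since $J$ exchanges $a$ and $b$, these potentials send $b^k$ to the $a^k$-equation and $a^k$ to the $b^k$-equation. They send mixed profiles to mixed profiles. As $r_k\le\ell_k$, their contributions obey the bounds of the preceding paragraph.

\subsubsection{Estimates for the collision}
By Lemma \ref{high}, \eqref{amp} and \eqref{Sig}, for $(j,l)\ne(0,0)$ we have
\[
M_{j,l}=\kappa_n|\xi_{j,l}|^{-\nu}a_j^n\wedge a_l^{n+1}+M_{j,l}'.
\]
The first family has norm at most $K^C/T$, and $\|M'\|\le K^C\Lam^{-\mu}/T$. The resulting part of $\cN(u)$ has norm at most $K^CA_n/T$. So its contribution to the $b$-components and the mixed components of $\mathcal H$ is at most $K^C\Lam^{-1}A_n\le K^C\Lam^{-\mu}hA_n$.

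In the $a$-components, the terms containing $M'$, a $b$-component or a mixed profile contribute at most $K^C\Lam^{-\mu}A_n$. The same estimates cover $(1-\zeta)\cN(u^\circ)$, in which $a^{n+1}=0$. Only two terms remain.

\smallskip
\noindent(i) \emph{The back-reaction on $a_j^n$.} This term is
\[
-\kappa_n^2\sum_l|\xi_{j,l}|^{-\nu}\big(a_j^n\wedge a_l^{n+1}\big)a_{-l}^{n+1}.
\]
It is supported in $\cT_{n+1}$. By the last part of Lemma \ref{transport}, \eqref{amp2} and \eqref{Gbd}, its contribution to $\|a^n\|_*$ is at most
\[
\Gam^Cw_{n+1}\lam_{n+1}^{-\nu}\widehat A^2A_n\le\Gam^C\ve^{-2}K^{-\mu}A_n\le\ve^6A_n.
\]

\smallskip
\noindent(ii) \emph{The amplification of $a_l^{n+1}$.} Together with the remaining part of $(\cP_0-\cP)v$, this term is
\[
\kappa_n^2\sum_j|\xi_{j,l}|^{-\nu}\big(a_j^n\wedge a_l^{n+1}\big)a_{-j}^n-|l|^{-\nu}Sa_l^{n+1}.
\]
It is supported in $\cT_n\cap\cT_{n+1}$, where $t\ge-3\ell_n$. On that set $\|a_1^n-P\|\les\ve^5A_n$. Also $|\xi_{\pm1,l}|=|l|\lam_{n+1}(1+O(K^{-1}))$. So the terms $j=\pm1$ cancel the term with $S$, up to a relative error $O(\ve^5+K^{-1})$. The terms with $|j|\ge3$ are quadratic in the higher harmonics of $a^n$. By \eqref{amp} and \eqref{size}, the whole expression has weighted norm at most
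\[
\Gam^CT^{-1}\big(\ve^5+K^{-1}+\ve^{7/2}\big)\widehat A.
\]
By Lemma \ref{ampl}(iii) it contributes at most $\Gam^C\ve^{1/2}$ to $\|\mathcal H(v)\|_{\mathcal X}$. This proves \eqref{claim}.

\subsection{Conclusion}
Let $u$ be the solution just found, and let $U'$ be the function \eqref{rep}. It equals $U$ for $t\le-\frac92\ell_n$. We check the five assertions of Proposition \ref{step}.

\smallskip
\noindent(i) For $t\ge t_{n+1}$ the tubes are disjoint, so the mixed profiles vanish. By \eqref{ev}, setting $z=1$ costs a factor $6$ in the radii, which the definition of a state allows. The bound \eqref{S1} at level $n+1$ follows from \eqref{size}, since $CB_n\ve_n^{-1}\le B_{n+1}$. By \eqref{Gbd}, \eqref{lin}, \eqref{copy} and $\|v-v^0\|_{\mathcal X}\le1$, we have, with $\rho=(w_{n+3},w_{n+1}/6)$,
\begin{align*}
\big|\ul{a_1^{n+1}}\,G^{-1}-A_{n+1}\Phi_{n+1}\big|_\rho&\le\Gam^C\ve_nA_{n+1},\\
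\sum_{|l|\ge3}2^{|l|}\big|\ul{a_l^{n+1}}\,G^{-1}\big|_\rho&\le\Gam^C\ve_n^2A_{n+1}.
\end{align*}
Since $\ve_{n+1}=\ve_n^{1+o(1)}$, these bounds imply \eqref{S2} at level $n+1$.

\smallskip
\noindent(ii) Set $z=1$ in \eqref{prof}, multiply by the phases and sum. All norms involved are at most $\lam^C$, and the factors $2^{|j|+|l|}$ absorb the derivatives of the phases. By Lemmas \ref{alg} and \ref{high}, up to $n$-negligible errors,
\[
\cP v,\quad \cN(u),\quad \cN(u^\circ)\qquad\text{become}\qquad \cD\big(U'-(1-\zeta)U\big),\quad M[U']JU',\quad M[U]JU.
\]
The term $\zeta'(u^\circ+u^{\rm s})$ becomes $\zeta'U+F_{n+1}\bv$. Rearranging gives (ii).

\smallskip
\noindent(iii) For $t<-3\ell_n$ the tubes $\cT_n$ and $\cT_{n+1}$ are disjoint. For these times, every operation of \eqref{fix} in $\cT_{n+1}$ acts on the rows $a^{n+1},b^{n+1}$ by scalar operators, and $\cP_0^{-1}$ is causal. So the iteration preserves the property that these rows are multiples of $\bv$ for $t<-3\ell_n$. The formula on $\cT_n\setminus\cT_{n+1}$ follows from \eqref{S2}, \eqref{size}, $L_n\Phi_n=0$ and $\|v-v^0\|_{\mathcal X}\le1$.

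\smallskip
\noindent(iv) The derivative bounds follow from \eqref{ev} and \eqref{size}, since $r_k^{-1}\le C_k6^n$. Moreover,
\[
\|U'(t)\|_{L^{4/\nu}}\le K^C\sum_{k\le n}A_k\ell_k^{\nu/2},
\]
and we apply \eqref{amp2}.

\smallskip
\noindent(v) Expand $\det U'$ in harmonics and apply Lemma \ref{low}(ii) with $\mathcal O=\Omega_k$. By Lemma \ref{geom}, the mass and the packets of index less than $n$ contribute at most $K/\ell_n$, as in \eqref{slow}. The density of the pair has norm at most $K^CA_n^2$, and its support has distance $\gtrsim n^{-2}\ell_{n+1}$ from $\Omega_k$. For $k=n+1$ we use here that this density vanishes on $\cT_{n+1}\cap\{t<-3\ell_n\}$, by the proof of (iii). So the pair contributes at most $K^C\ell_n^\nu A_n^2\le K^C\Lam^\nu/\ell_n$. \qed

\section{Nonexistence of blow-up for $\gamma<1$}\label{sec-global}

In this section we prove Theorem \ref{global}. Now $1<\nu<2$. Let $P_{\le R}$ be a smooth projection to the spatial frequencies $|\xi|\les R$.

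\begin{lem}\label{bilinear}
Let $\chi,\chi'$ be columns with $\cD\chi=\cD\chi'=0$. For $2\le q\le\infty$,
\[
\|P_{\le R}(\chi\wedge\chi')\|_{L_t^qL_x^2}\les R^{1-\frac1q}\|\chi(0)\|_{L^2}\|\chi'(0)\|_{L^2}.
\]
\end{lem}

\begin{proof}
The case $q=\infty$ is Bernstein's inequality, so it is enough to treat $q=2$. By orthogonality we may assume that each wave has Fourier support in a square of side $R$. We may also assume that $\widehat\chi(t,\xi)$ is $e^{\mp it|\xi|}e(\om)$ times a scalar function of $\xi$, where $\om=\pm\xi/|\xi|$, and similarly for $\chi'$. Note that $|e(\om)\wedge e(\om')|=\frac12|\om-\om'|$.

Fix $\xi+\xi'$ and $\pm|\xi|\pm'|\xi'|$. For almost every choice, $\xi$ then lies on an ellipse or on a branch of a hyperbola. The part of this convex curve inside a square of side $R$ has length $O(R)$. The gradient of the constraint is $\om-\om'$. By Plancherel's theorem and the Cauchy--Schwarz inequality, the square of the constant in the lemma is bounded by the supremum over these arcs of
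\[
C\int\frac{|e(\om)\wedge e(\om')|^2}{|\om-\om'|}\,d\mathcal H^1\les R.\qedhere
\]
\end{proof}

Let $U^p_\cD$ and $V^p_\cD$ be the spaces of \cite{hhk} adapted to the free group of $\cD$. We use three facts from that paper.
\begin{itemize}
\item For $q>2$, $U_\cD^2\subset V_\cD^2\subset U_\cD^q\subset L_t^\infty L_x^2$.
\item An $L_t^qL_x^2$ bound for a spatial bilinear operator on free waves extends to $U_\cD^q\times U_\cD^q$.
\item The $U_\cD^2$ norm of the Duhamel integral of $F$ is bounded by the supremum of $|\iint F\cdot\chi|$ over $\|\chi\|_{V_\cD^2}\le1$.
\end{itemize}

Choose $q>2$ with $2-\frac2q<\nu$, and let $T\le1$. We decompose $|D|^{-\nu}$ dyadically and use Lemma \ref{bilinear} on the pieces $R\ge1$. The part $|\xi|\le1$ has a bounded kernel, because $\nu<2$. Hence
\[
\Big|\int_0^T\!\!\int|D|^{-\nu}(\chi_1\wedge\chi_2)\,(\chi_3\wedge\chi_4)\,dxdt\Big|
\les\Big(T+T^{1-\frac2q}\sum_{R\in2^{\mathbb N_0}}R^{2-\frac2q-\nu}\Big)\prod_{i=1}^4\|\chi_i\|_{V_\cD^2}.
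\]
Now $\det U$ is the wedge product of the columns of $U$, and $J\chi_3\cdot\chi_4=\chi_3\wedge\chi_4$. So the Duhamel integral of the cubic term in \eqref{realeq} is a trilinear map on $V_\cD^2([0,T])$ of norm $O(T^{1-2/q})$. The mass term gives a linear map of norm $O(mT)$.

By contraction there is a unique solution in $C([0,T];L^2)\cap V_\cD^2$. It depends on the data in a Lipschitz way, and $T$ depends only on the charge. By Leibniz' rule and induction on the order, derivatives in $L^2$ are propagated on the same interval, again with Lipschitz dependence. The charge is conserved for smooth solutions, and hence for all solutions by approximation. So the argument can be repeated indefinitely in both time directions. This proves Theorem \ref{global}. \qed

\begin{thebibliography}{99}

\bibitem{abc} L. Alp\"oge, T. Buckmaster and M. P. Coiculescu, \emph{Finite-time singularity formation for the three-dimensional Euler equations}, arXiv:2611.26772.

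\bibitem{bk} L. Boutet de Monvel and P. Kr\'ee, \emph{Pseudo-differential operators and Gevrey classes}, Ann. Inst. Fourier 17 (1967), 295--323.

\bibitem{cahe} T. Candy and S. Herr, \emph{On the Majorana condition for nonlinear Dirac systems}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 35 (2018), 1707--1717.

\bibitem{chn} T. Candy, S. Herr and K. Nakanishi, \emph{Global existence and scattering of large solutions of the cubic Dirac equation}, arXiv:2611.27672.

\bibitem{chagla} J. M. Chadam and R. T. Glassey, \emph{On certain global solutions of the Cauchy problem for the (classical) coupled Klein--Gordon--Dirac equations in one and three space dimensions}, Arch. Rational Mech. Anal. 54 (1974), 223--237.

\bibitem{chl} Y. Cho, S. Hong and K. Lee, \emph{Conditional large-data global well-posedness of Dirac equation with Hartree-type nonlinearity}, arXiv:2203.16938.

\bibitem{clo} Y. Cho, K. Lee and T. Ozawa, \emph{Small data scattering of 2d Hartree type Dirac equations}, arXiv:2107.13765.

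\bibitem{ckstt} J. Colliander, M. Keel, G. Staffilani, H. Takaoka and T. Tao, \emph{Transfer of energy to high frequencies in the cubic defocusing nonlinear Schr\"odinger equation}, Invent. Math. 181 (2010), 39--113.

\bibitem{cm} D. C\'ordoba and L. Mart\'inez-Zoroa, \emph{Blow-up for the incompressible 3D-Euler equations with uniform $C^{1,\frac12-\epsilon}\cap L^2$ force}, arXiv:2309.08495.

\bibitem{cmz} D. C\'ordoba, L. Mart\'inez-Zoroa and F. Zheng, \emph{Finite time singularities to the 3D incompressible Euler equations for solutions in $C^\infty(\R^3\setminus\{0\})\cap C^{1,\alpha}\cap L^2$}, arXiv:2308.12197.

\bibitem{dfs} P. D'Ancona, D. Foschi and S. Selberg, \emph{Local well-posedness below the charge norm for the Dirac--Klein--Gordon system in two space dimensions}, J. Hyperbolic Differ. Equ. 4 (2007), 295--330.

\bibitem{danok} P. D'Ancona and M. Okamoto, \emph{Blowup and ill-posedness results for a Dirac equation without gauge invariance}, Evol. Equ. Control Theory 5 (2016), 225--234.

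\bibitem{frle} J. Fr\"ohlich and E. Lenzmann, \emph{Blowup for nonlinear wave equations describing boson stars}, Comm. Pure Appl. Math. 60 (2007), 1691--1705.

\bibitem{gal} A. Galindo, \emph{A remarkable invariance of classical Dirac Lagrangians}, Lett. Nuovo Cimento 20 (1977), 210--212.

\bibitem{geosha} V. Georgiev and B. Shakarov, \emph{Global $H^s$, $s>0$ large data solutions of 2D Dirac equation with Hartree type interaction}, arXiv:2005.06853.

\bibitem{hhk} M. Hadac, S. Herr and H. Koch, \emph{Well-posedness and scattering for the KP-II equation in a critical space}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 26 (2009), 917--941; erratum, ibid. 27 (2010), 971--972.

\bibitem{hupe} H. Huh and D. E. Pelinovsky, \emph{Nonexistence of self-similar blowup for the nonlinear Dirac equations in $(1+1)$ dimensions}, arXiv:1810.10365.

\bibitem{jmr} J.-L. Joly, G. M\'etivier and J. Rauch, \emph{Coherent and focusing multidimensional nonlinear geometric optics}, Ann. Sci. \'Ecole Norm. Sup. 28 (1995), 51--113.

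\bibitem{leya} K. Lee and C. Yang, \emph{Long-range scattering for 2D Dirac--Hartree equations}, arXiv:2608.12672.

\bibitem{merle} F. Merle, \emph{Construction of solutions with exactly $k$ blow-up points for the Schr\"odinger equation with critical nonlinearity}, Comm. Math. Phys. 129 (1990), 223--240.

\bibitem{oai} OpenAI, \emph{Finite time blowup for the Euler equation}, preprint, 2026.

\bibitem{ozya} T. Ozawa and K. Yamauchi, \emph{Structure of Dirac matrices and invariants for nonlinear Dirac equations}, Differential Integral Equations 17 (2004), 971--982.

\bibitem{tes} A. Tesfahun, \emph{Long-time behavior of solutions to cubic Dirac equation with Hartree type nonlinearity in $\R^{1+2}$}, Int. Math. Res. Not. IMRN (2020), 6489--6538.

\bibitem{zheng} F. Zheng, \emph{Finite-time blowup of the Euler equation without forcing}, arXiv:2610.02509.

\end{thebibliography}

\end{document}
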